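\documentclass[oneside,reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Div}{\operatorname{div}}

\begin{document}
\title[Oblique collision of jets]{Steady oblique collision of two three-dimensional jets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two equal round jets which meet at an angle spread into a thin flat sheet. This classical flow is neither plane nor axially symmetric, and its free boundary problem is not elliptic. We prove that it exists, as an exact irrotational solution of the steady Euler equations with constant pressure on the free surfaces, whenever the collision is close to head-on. The cross-section of the jets may be any analytic domain close to a disc. Equivalently, we solve the problem of the slightly oblique impact of a three-dimensional jet on a plane. The solution is locally unique in a class of analytic functions, depends analytically on the angle and the cross-section, and determines the distribution of thickness in the sheet. The main step is to show that the axially symmetric collision, which is not known explicitly, is non-degenerate in every azimuthal mode.
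\end{abstract}
\maketitle

\section{Introduction}

A steady irrotational flow of an ideal fluid of unit density satisfies
\[
\Div\mathbf u=0,\qquad \mathbf u\cdot\nabla\mathbf u+\nabla P=0,\qquad \nabla\times\mathbf u=0 .
\]
We neglect gravity and surface tension, so that $P$ equals the atmospheric pressure $P_{at}$ on the free surfaces. We normalize the speed there to be one. Then $\mathbf u=\nabla\phi$ and $P=P_{at}+\frac12(1-|\nabla\phi|^2)$, where the potential $\phi$ and the unknown fluid domain $\Omega\subset\R^3$ satisfy
\begin{equation}\label{fbp}
\Delta\phi=0\ \text{ in }\Omega,\qquad \p_n\phi=0\ \text{ and }\ |\nabla\phi|=1\ \text{ on }\p\Omega .
\end{equation}

Let $(r,\theta,z)$ be the cylindrical coordinates of $x\in\R^3$. Let $\mathcal R_\e$ be the rotation about the $x_2$-axis which takes $-e_z$ to $\mathbf e=(\sin\e,0,-\cos\e)$, and let $(r',\theta',z')$ be the cylindrical coordinates of $\mathcal R_\e^{-1}x$. One jet arrives from $z=+\infty$ with velocity $\mathbf e$ and cross-section
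\[
D=\{r'<1+\eta(\theta')\},
\]
and the other jet is its mirror image in the plane $z=0$. For $d>0$ and a real function $\eta=\sum\eta_me^{im\theta}$ we write $\|\eta\|_{(d)}=\sum e^{d|m|}|\eta_m|$.

\subsection{Oblique collision problem and main results}
\

{\bf Oblique collision problem.} Given the angle $\e$ and the cross-section $D$, find a steady flow in which the two jets merge and leave as a sheet.

{\bf A solution to the oblique collision problem.} This is a domain $\Omega$ of class $C^2$ and a function $\phi\in C^2(\overline\Omega)$, both symmetric in $z$, which satisfy \eqref{fbp}, and such that outside a bounded set $\Omega$ consists of

(1) a jet $\{r'<R_*(z',\theta')\}$, where $R_*\to1+\eta$ and $\nabla\phi\to\mathbf e$ uniformly as $z'\to+\infty$;

(2) the mirror image of this jet;

(3) a sheet $\{|z|<H(r,\theta)\}$, where $H\to0$ and $\nabla\phi-e_r\to0$ uniformly as $r\to+\infty$.

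The upper half of a solution is the impact of a single jet on the rigid plane $z=0$. Our main result is the following.

\begin{theorem}\label{thm1}
For every $d>0$ there is $\e_0>0$ such that the oblique collision problem has a solution whenever $|\e|+\|\eta\|_{(d)}<\e_0$. The solution is of class $C^{2,1/2}$, it satisfies $P>P_{at}$ in $\Omega$, and it has exactly one stagnation point.
\end{theorem}

The case $\eta=0$ is the collision of two exactly round jets. The flow has no axis of rotational symmetry if $\e\ne0$ or if $D$ is not a disc.

The solution is constructed as a deformation \eqref{ansatz} of the head-on collision. The deformation is described by a pair $(\psi,w)$ in a Banach space $\X$ of functions analytic in $\theta$, which is defined in Section \ref{spaces}.

\begin{theorem}\label{thm2}(Local uniqueness) If $\e_0$ is small enough, there is a neighborhood of $0$ in $\X$ which, for $|\e|+\|\eta\|_{(d)}<\e_0$, contains exactly one pair $(\psi,w)$ for which \eqref{ansatz} solves \eqref{fbp}. This pair is a real analytic function of $(\e,\eta)$.
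\end{theorem}

The last result describes the far fields.

\begin{theorem}\label{thm3}
There are $\mu>0$ and a positive analytic function $Q(\theta)$ such that
\[
R_*=1+\eta+O(e^{-\mu z'}),\qquad \nabla\phi=\mathbf e+O(e^{-\mu z'})\qquad\text{in the upper jet},
\]
\[
H=\frac{Q(\theta)}r+O(r^{-2}),\qquad \nabla\phi=e_r+O(r^{-1})\qquad\text{in the sheet}.
\]
The function $Q$ depends analytically on $(\e,\eta)$, and
\begin{equation}\label{mom}
\int_0^{2\pi}Q\,d\theta=|D|,\qquad \int_0^{2\pi}Qe^{i\theta}d\theta=|D|\sin\e .
\end{equation}
For round jets, $Q=\frac12+\e\cos\theta+O(\e^2)$.
\end{theorem}

\begin{remark}
The two fluids may have different densities $\varrho_\pm$ if their stagnation pressures agree. For $\lambda>0$, the velocities $\sqrt{\lambda/\varrho_\pm}\,\nabla\phi$ in $\Omega\cap\{\pm z>0\}$ give a flow with a contact discontinuity on $z=0$.
\end{remark}

\begin{remark}
The jets are free, that is, there are no nozzles. We do not treat large angles, cross-sections of finite smoothness, or collisions without mirror symmetry.
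\end{remark}

\subsection{Motivation and history of the problem}
For plane jets, the oblique impact on a wall is solved explicitly by the hodograph method; see Birkhoff and Zarantonello \cite{BZ}. Conservation of mass and momentum then gives the widths of the two outgoing streams. For round jets the same laws give only the three moments \eqref{mom} of the unknown function $Q$. The distribution of the fluid in the sheet was studied by Taylor \cite{T1,T2}, and an approximate formula was proposed by Hasson and Peck \cite{HP}. See Bush and Hasha \cite{BH} for later experiments.

The existence theory of free surface flows in space began with the axially symmetric cavities of Garabedian, Lewy and Schiffer \cite{GLS}. The variational method of Alt, Caffarelli and Friedman \cite{AC,ACF1,ACF2,F1} covers large classes of plane and axially symmetric jets. Friedman \cite{F2} proposed to extend it to colliding jets, and Du and Wang \cite{DW} treated two jets issuing from coaxial axially symmetric nozzles. Their paper is our starting point. Axially symmetric compressible jets were studied by Chen \cite{Ch} and by Cheng, Du and Zhang \cite{CDZ}. The uniqueness of plane asymmetric jets was recently proved by Cheng and Gu \cite{CG}.

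All these existence and uniqueness results use a stream function, which turns \eqref{fbp} into an elliptic problem of Bernoulli type in two variables. We know of no earlier existence theorem for colliding or impinging jets which are neither plane nor axially symmetric. In that case the problem changes type. If the free surface has curvature $\kappa>0$ in the direction $x_1$ of the flow, the linearized boundary operator has the symbol $|\xi|-\xi_1^2/\kappa$, which vanishes at arbitrarily high frequencies. The same loss of ellipticity leads to small divisors for three-dimensional gravity waves, where it was overcome by Iooss and Plotnikov \cite{IP} near a uniform stream.

\subsection{Methodology}
We perturb the axially symmetric collision. There are two difficulties.

The first is the loss of derivatives. We regard the arc length along the free streamlines as a time variable, and prescribe the cross-section and the velocity at time $-\infty$. The unknowns are analytic in $\theta$, with a radius of analyticity which decreases downstream, as in the abstract Cauchy--Kovalevskaya theorem of Ovsyannikov and Nirenberg \cite{N}. The jet straightens and the sheet thins fast enough for a finite total loss of radius to suffice. The ordinary implicit function theorem then applies.

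The second difficulty is the main one. The problem is not a true evolution, since the Laplace equation carries information upstream. Thus in any of the lower modes $e^{im\theta}$ there could be a linearized flow with zero upstream data, and no small parameter is available to exclude it. We exclude it by a weighted energy estimate for a generalized stream function in the sense of Weinstein \cite{W}, with weights of Agmon type \cite{Ag}. The estimate closes because of three quantitative properties of the axially symmetric flow: its free streamline turns by exactly $\pi/2$; it satisfies a strengthened stability inequality (Lemma \ref{stab}); and its curvature has an explicit bound (Lemma \ref{curv}). The last is proved by comparison with the classical plane flow in the hodograph variables.

Section 2 introduces the reference flow and the linearized problem. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections 3, 4 and 5. The Appendix contains the construction of the reference flow and an elementary inequality.

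\section{Mathematical settings of the free boundary problem}

An axially symmetric flow has a stream function $\Psi(r,z)$. Its downward and radial velocities are
\[
U=\Psi_r/r=q\cos\alpha,\qquad V=\Psi_z/r=q\sin\alpha .
\]
Throughout the paper we write
\[
a=\sin\alpha,\qquad c=\cos\alpha,\qquad \LL=\p_r^2+\p_z^2-r^{-1}\p_r .
\]
The subscripts $s$ and $n$ denote derivatives along $\mathbf t=(a,-c)$ and $\mathbf n=(c,a)$ in the $(r,z)$-plane. A function is $O_*(r^{-l})$ if its derivatives of order $j$ are $O(r^{j-l})$ for all $j\ge0$. This notation reflects the thickness $1/r$ of the sheet.

\begin{prop}\label{base}
There are a smooth curve $\Gamma\subset\{r>1,\ z>0\}$, which together with the two half-axes bounds a domain $G$, and a function $\Psi$, with $\Psi/r^2$ smooth in $\overline G$, such that
\[
\LL\Psi=0\ \text{ in }G,\qquad \Psi=0\ \text{ on the half-axes},\qquad \Psi=\tfrac12,\ \ q=1\ \text{ on }\Gamma .
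\]
They have the following properties.

(1) $U>0$, $V>0$ and $q<1$ in $G$. On $\Gamma$ the curvature $\kappa=\alpha_s$ is positive, and $\alpha$ increases from $0$ to $\pi/2$.

(2) For large $z$, $\Gamma$ is a graph $r=R(z)$. For some $\mu_0>0$, the functions $R-1$, $U-1$, $V$ and all their derivatives are $O(e^{-\mu_0z})$.

(3) For large $r$, $\Gamma$ is a graph $z=h(r)$ with $rh\to\frac12$, and
\[
V=1+O_*(r^{-4}),\quad U=z/r+O_*(r^{-4}),\quad \kappa=O_*(r^{-3}),\quad (rh)'=O_*(r^{-3}).
\]
\end{prop}

The existence of this flow follows from the standard variational method. We give a proof in the Appendix because we need the rates in (2) and (3).

Rotating $G$ about the axis and reflecting in $z=0$, we obtain a solution $(\Omega_0,\phi_0)$ of \eqref{fbp}. Let $\Sigma_0$ be its upper free surface. On $\Gamma$ we use $s=\phi_0$ as arc length. Every ball of a fixed large radius has at least half of its volume outside $\Omega_0$. The mean value inequality for $v^+$, extended by zero, therefore shows that for bounded $v$ and $M\ge0$,
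\begin{equation}\label{MP}
-\Delta v\le M\ \text{ in }\Omega_0,\quad v\le0\ \text{ on }\p\Omega_0\qquad\Longrightarrow\qquad v\le CM .
\end{equation}
The same holds in subdomains of $\Omega_0$.

Put $\Lambda=\log q+i\alpha=\log(U+iV)$. The flow is incompressible and irrotational exactly when
\begin{equation}\label{CR}
\Lambda_s=i\Lambda_n-a/r .
\end{equation}
With plane divergences, this gives $(\p_r^2+\p_z^2)\Lambda=-\Div(a\mathbf t/r)-i\Div(a\mathbf n/r)$. Since $\Div\mathbf t=\alpha_n$ and $\Div\mathbf n=-\alpha_s$, we obtain
\begin{equation}\label{LLam}
\LL\Lambda+\frac{2c}r\Lambda_n=\frac{2a^2+iac}{r^2}.
\end{equation}
On $\Gamma$, \eqref{CR} gives
\begin{equation}\label{onG}
q_n=\kappa,\qquad \alpha_n=-a/r,\qquad U_n=\kappa c+a^2/r,\qquad (rV)_n=\kappa\, rV .
\end{equation}

Now change $\phi_0$ by $\psi$ and displace $\Sigma_0$ by $w/r$ along $\mathbf n$. To first order, the boundary conditions in \eqref{fbp} become $\psi_n=\Div_{\Sigma_0}(w\mathbf t/r)$ and $\psi_s+q_nw/r=0$. The linearized operator is therefore
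\begin{equation}\label{L}
L(\psi,w)=\big(\Delta\psi,\ \ r\psi_n-w_s,\ \ \psi_s+\kappa w/r\big).
\end{equation}

\section{Existence of the obliquely colliding jets}

\subsection{Estimates of the reference flow}

\begin{lemma}\label{encl}
$\Psi\le r^2U\le4\Psi$ in $\overline G$.
\end{lemma}
\begin{proof}
The function $v=r^2U-j\Psi$ satisfies
\[
\LL v=2rU_r=2v_r/r+2(j-2)U .
\]
It vanishes on the half-axes. It equals $(2-j)\Psi+o(1)$ in the jet and $(1-j)\Psi+o(1)$ in the sheet. Hence, if the lemma fails, $v$ attains on $\Gamma$ a negative minimum for $j=1$ or a positive maximum for $j=4$. At that point $v_s=0$, which means $r\kappa=2c$. By \eqref{onG}, $v_n=r(1+3c^2-j)$ there. This is positive for $j=1$ and negative for $j=4$, which is impossible since $\mathbf n$ is the outer normal.
\end{proof}

\begin{lemma}\label{curv}
$r\kappa\le6.72$ on $\Gamma$.
\end{lemma}
\begin{proof}
Let $W=U+iV$, which lies in the open quarter disc, and set
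\[
f=\xi+i\beta=\log\frac{1+W^2}{1-W^2},\qquad\text{so that}\qquad \tan\beta=\frac{2q^2\sin2\alpha}{1-q^4}.
\]
As a function of $W$, $\beta/\pi$ is the stream function of the plane impact. In $G$ we have $0<\beta<\pi/2$ and $\beta\le2\arctan q^2\le2q^2$. On $\Gamma$ we have $\beta=\pi/2$ and $\beta_n=\kappa/(ac)$.

{\bf Step 1.} We derive an equation for $\beta$. The derivatives of $f$ with respect to $\Lambda$ are $f'=2\sinh f$ and $f''=2f'\cosh f$. By \eqref{CR} and \eqref{LLam},
\[
\LL f+\frac{2c}rf_n=\frac{a^2}{r^2}f''-\frac{4ia}r(\cosh f)f_n+\frac{2a^2+iac}{r^2}f',\qquad \xi_n=\beta_s+\frac ar\operatorname{Im}f' .
\]
From $W^2=\tanh(f/2)$ we get $\sinh\xi=\cot2\alpha\sin\beta$ and $\cosh\xi-\cos\beta=q^2\sin\beta/\sin2\alpha$. Taking imaginary parts gives
\begin{equation}\label{beta}
\begin{aligned}
\LL\beta={}&-\frac{2c}r\big(\cos^2\beta+\tan^2\alpha\sin^2\beta\big)\beta_n-\frac{4a}r\cosh\xi\cos\beta\;\beta_s\\
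&+\frac1{r^2}\big(\cos2\alpha\sin\beta\cos\beta+2q^2\tan\alpha\sin^2\beta\big).
\end{aligned}
\end{equation}

{\bf Step 2.} Let $\B(\Psi)=\pi\Psi-0.435\,\Psi(\frac12-\Psi)$. We claim that $\beta\ge\B(\Psi)$ in $G$.

Suppose that $\inf(\beta-\B)<-d_0<0$. On the set $\{\beta-\B\le-d_0\}$ we have $\Psi\ge d_0/\pi$, so $r$ is bounded below. Also $r$ is bounded above there, since $\cot\beta\le Cr^{-2}/\Psi$ in the sheet by Proposition \ref{base} and Lemma \ref{encl}. Thus $U\ge\Psi/r^2$ is bounded below, and the coefficients of $\beta_n$ and $\beta_s$ in \eqref{beta} are bounded on this set.

For small $\iota>0$, the function $\beta-\B(\Psi)+\iota z$ attains its minimum at a point of this set, which lies in $G$. At that point
\[
\beta_n=\B'rq+O(\iota),\qquad \beta_s=O(\iota),\qquad r^2\LL\beta\ge\B''r^4q^2\ge3.48\,\Psi^2q^2,
\]
where we used $r^2\ge2\Psi$, a consequence of $U\le1$. By Lemma \ref{encl} and the convexity of $\B$, we also have $\B'r^2U\ge\B'\Psi\ge\B>\beta$. Hence \eqref{beta} gives
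\begin{align*}
r^2\LL\beta&\le\sin\beta\cos\beta-2\beta\cos^2\beta+2\sin^2\beta\,(q^2\tan\alpha-\beta\tan^2\alpha)+O(\iota)\\
&\le\sin\beta\cos\beta-2\beta\cos^2\beta+\frac{q^4\sin^2\beta}{2\beta}+O(\iota).
\end{align*}
By Lemma \ref{elem} and $\beta<\pi\Psi$, this is at most $0.35\pi^2\Psi^2q^2+O(\iota)$. Since $0.35\pi^2<3.46$ and $\Psi q$ is bounded below, we get a contradiction as $\iota\to0$.

{\bf Step 3.} On $\Gamma$ we have $\beta=\B(\Psi)$, so $\kappa/(ac)\le\B'(\frac12)r<3.36\,r$. Lemma \ref{encl} gives $r^2c\le2$ on $\Gamma$, and the result follows.
\end{proof}

For $b=0$, the next inequality expresses the stability of the reference flow. The point is that the coefficient of $\kappa$ can be nearly doubled at the cost of a term of order zero.

\begin{lemma}\label{stab}
Let $0\le b<1$ and $Y=rVU^b$. Let $v\in C^1(\overline G)$ vanish on the half-axes, with $\int_G(|\nabla v|^2+v^2/r^2)\,r^{-1}drdz<\infty$. Then
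\[
\int_G\Big(|\nabla v|^2+\frac b{1-b}\frac{v^2}{r^2}\Big)\frac{drdz}r\ge\int_\Gamma\Big((1+b)\kappa+\frac{ba^2}{rc}\Big)v^2\frac{ds}r+\int_GY^2\Big|\nabla\frac vY\Big|^2\frac{drdz}r .
\]
\end{lemma}
\begin{proof}
We have $\LL(rV)=0$ and $\LL U=-2U_r/r$. Moreover $\nabla(rV)=r(U_z,-U_r)$ is orthogonal to $\nabla U$. Therefore
\[
\frac{\LL Y}Y=-b(1-b)\frac{|\nabla U|^2}{U^2}-\frac{2b}r\frac{U_r}U\le\frac b{(1-b)r^2}.
\]
By \eqref{onG}, $Y_n/Y=(1+b)\kappa+ba^2/(rc)$ on $\Gamma$. If $v$ has compact support in $G\cup\Gamma$, divide the identity $|\nabla v|^2=Y^2|\nabla(v/Y)|^2+\nabla Y\cdot\nabla(v^2/Y)$ by $r$ and integrate by parts. The general case follows by cutting off and using Fatou's lemma.
\end{proof}

\subsection{Non-degeneracy of the reference flow}

\begin{prop}\label{nondeg}
Let $m\ge0$ be an integer. Let $\psi(r,z)e^{im\theta}\in C^2(\overline{\Omega_0})$ be harmonic and even in $z$, and let $w\in C^1(\Gamma)$ satisfy
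\begin{equation}\label{bc}
w_s=r\psi_n,\qquad \psi_s=-\kappa w/r\qquad\text{on }\Gamma .
\end{equation}
Suppose that $\psi$ and $(1+r)\nabla\psi$ in $G$, and $w$ on $\Gamma$, are bounded by $Ce^{-\mu z}$ for some $\mu>0$. Then $\psi=0$ and $w=0$.
\end{prop}

\begin{proof}
We may assume that $\psi$ and $w$ are real.

{\bf Step 1. A stream function.} Set $y=r^{-m}\int_0^r\varrho^{m+1}\psi_z(\varrho,z)\,d\varrho$. It vanishes on both half-axes. The equation for $\psi$ gives
\[
y_r=r\psi_z-my/r,\qquad y_z=m\psi-r\psi_r,\qquad \LL y=m(m+2)y/r^2 .
\]
In the sheet $y=O(1/r)$ and $\nabla y=O(1)$. On $\Gamma$, \eqref{bc} gives
\begin{equation}\label{ybc}
y_n=\kappa w+ma\psi-mcy/r,\qquad (w-y)_s=may/r+mc\psi .
\end{equation}

If $m=0$, then $w=y$ and $y_n=\kappa y$ on $\Gamma$, so that $\int_G|\nabla y|^2/r=\int_\Gamma\kappa y^2/r$. By Lemma \ref{stab} with $b=0$, $y$ is a multiple of $rV$. Since $y$ vanishes on $z=0$, we get $y=0$, and the conclusion follows. From now on $m\ge1$.

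{\bf Step 2. Decay in the jet.} Suppose that $\psi,\nabla\psi=O(e^{-\nu z})$. By \eqref{bc}, $w$ and $w_s$ have the same decay, and then $\psi,\psi_s,\psi_{ss}=O(e^{-(\nu+\mu_0)z})$ on $\Gamma$. Let $\nu'=\min\{\nu+\mu_0,m+\frac23\}$. The first positive zero of the Bessel function $J_m$ exceeds $\sqrt{m(m+2)}>m+\frac23$; see \cite[\S15.3]{Wa}. Thus $e^{-\nu'z}J_m(\nu'r)$ is a positive solution of the equation for $\psi$ in the far part of the jet. The maximum principle and boundary gradient estimates give $\psi,\nabla\psi=O(e^{-\nu'z})$. After finitely many steps we reach $\nu=m+\frac23$. This makes all the integrals below converge, with no contribution from infinity.

{\bf Step 3. The weighted inequality.} Put
\[
\tau=m+\tfrac12,\qquad b=\frac{4m-1}{4m+3},\qquad\text{so that}\qquad \frac b{1-b}=m(m+2)-\tau^2 .
\]
On $\Gamma$ we use the variable $t=t(s)=\int_0^sds/r$, and a prime now denotes $d/dt$. Set
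\[
K=r\kappa=\alpha',\quad E=r^{-1/2}e^{-\tau t},\quad \hat y=Ey,\quad \hat w=Ew,\quad S=Er\psi,\quad g=K\hat w .
\]
By \eqref{bc} and \eqref{ybc},
\[
S'=-(\tau-\tfrac a2)S-g,\qquad (\hat w-\hat y)'=-(\tau+\tfrac a2)(\hat w-\hat y)+m(a\hat y+cS).
\]
Let $T$ be the bounded solution of $T'=(\tau+\frac a2)T-g$. Integrating $(T(\hat w-\hat y))'$ over $\R$, we obtain
\begin{equation}\label{I}
I:=\int K\hat w^2dt=\int\big(\hat y(g+maT)+mcST\big)dt .
\end{equation}

Next let $\Theta=\tau\,t(\phi_0)$ in $G$. From any point of $G$, follow the level curve of $\phi_0$ in the direction $\mathbf n$. Along it $r$ and $z$ increase, so $r$ stays bounded, and $\Psi_n\ge\Psi/r$ by Lemma \ref{encl}. Hence the curve reaches $\Gamma$, at a larger value of $r$. Since $q\le1$, it follows that $|\nabla\Theta|\le\tau/r$. For $v=e^{-\Theta}y$, the equation for $y$ now gives
\[
\int_\Gamma e^{-2\Theta}yy_n\frac{ds}r=\int_G\Big(|\nabla v|^2+\Big(\frac{m(m+2)}{r^2}-|\nabla\Theta|^2\Big)v^2\Big)\frac{drdz}r
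\ge\int_G\Big(|\nabla v|^2+\frac b{1-b}\frac{v^2}{r^2}\Big)\frac{drdz}r .
\]
By Lemma \ref{stab} and \eqref{ybc},
\[
0\le\int\Big(\hat y(g+maS)-\Big((1+b)K+mc+\frac{ba^2}c\Big)\hat y^2\Big)dt .
\]
We add this to \eqref{I} and use
\[
2g\hat y-(1+b)K\hat y^2\le\frac{K\hat w^2}{1+b},\qquad ma(S+T)\hat y-\Big(mc+\frac{ba^2}c\Big)\hat y^2\le\frac{m\gamma}4(S+T)^2,
\]
where
\[
\gamma=\frac{a^2c}{c^2+pa^2},\qquad p=\frac bm .
\]
Since $b/(1+b)=(4m-1)/(8m+2)$, the result is
\begin{equation}\label{key}
\frac{4m-1}{8m+2}\,I\le J:=m\int\Big(\frac\gamma4(S+T)^2+cST\Big)dt .
\end{equation}
We show that \eqref{key} forces $I=0$. Then $w=0$, so $\psi=0$ on $\Gamma$, and $\psi=0$ by \eqref{MP}.

{\bf Step 4. The case $m\ge6$.} Since $\tau\pm\frac a2\ge m$, the equations for $S$ and $T$ give, in $L^2(dt)$,
\[
\tfrac m2\big(\|S+T\|^2+\|T-S\|^2\big)=m\big(\|S\|^2+\|T\|^2\big)\le\|g\|\,\|T-S\| .
\]
Hence $m^2\|S+T\|^2\le\|g\|^2\le6.72\,I$, by Lemma \ref{curv}. Here $p\le\frac17$ and $b\ge\frac{23}{27}$, so
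\[
\gamma+c=\frac{c(1+pa^2)}{p+(1-p)c^2}\le\frac{1+p}{2\sqrt{p(1-p)}}\le0.669\sqrt m .
\]
Using $4ST\le(S+T)^2$, we find
\[
J\le\frac{6.72\cdot0.669}{4\sqrt m}\,I\le0.459\,I .
\]
The left side of \eqref{key} is at least $0.46\,I$. Thus $I=0$.

{\bf Step 5. The case $1\le m\le5$.} We have $S(t)=-\int S_u(t)g(u)du$ and $T(t)=\int T_u(t)g(u)du$, where
\[
0\le S_u(t)\le e^{-m(t-u)}\chi_{\{t>u\}},\qquad 0\le T_u(t)\le e^{-\tau(u-t)}\chi_{\{t<u\}} .
\]
Therefore $J=\iint\mathcal N(u,v)g(u)g(v)\,dudv$, where $\mathcal N$ is symmetric and, for $u<v$,
\[
\mathcal N(u,v)=\frac m4\int_v^\infty\gamma S_uS_v\,dt+\frac m4\int_{-\infty}^u\gamma T_uT_v\,dt-\frac m4\int_u^v(\gamma+2c)S_uT_v\,dt .
\]
Since $xe^{-x}\le1/e$,
\[
-\frac{\sup(\gamma+2c)}{4e}\le\mathcal N\le\frac{4m+1}{4m+2}\,\frac{\sup\gamma}4 .
\]
Also $(\int|g|dt)^2\le I\int Kdt=\frac\pi2I$. Hence
\begin{equation}\label{Jlow}
J\le\frac\pi8\max\Big\{\frac{\sup(\gamma+2c)}e,\ \frac{4m+1}{4m+2}\sup\gamma\Big\}\,I .
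\end{equation}

Here $p\ge0.165$. The expression
\[
\gamma+2c-2=\frac{(1-c)^2\big(c-2p(1+c)\big)}{c^2+pa^2}
\]
can be positive only if $c>0.49$, and then it is at most $0.67(1-c)^2(c-0.49)/0.24<0.06$. So the first entry in \eqref{Jlow} contributes at most $2.06\pi/(8e)<0.298$.

For $m\le4$ we use $\gamma\le1/(2\sqrt p)$. For $m=5$ we use
\[
c-c^3\le\tfrac23c+\tfrac2{27}\le1.18\,(0.165+0.835c^2).
\]
This gives the following bounds.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{r|ccccc}
m&1&2&3&4&5\\ \hline
\sup\gamma\le&0.77&0.89&1.02&1.13&1.18\\
\frac\pi8\frac{4m+1}{4m+2}\sup\gamma\le&0.253&0.315&0.373&0.420&0.443\\
\frac{4m-1}{8m+2}\ge&0.300&0.388&0.423&0.441&0.452
\end{array}
\]
In each case \eqref{key} and \eqref{Jlow} give $I=0$.
\end{proof}

\subsection{Spaces of functions analytic in $\theta$}\label{spaces}
From now on, ``the jets'' and ``the sheet'' are the parts of $\Omega_0$ where $|z|$, respectively $r$, is large. Extend $s$ from $\Sigma_0$ to a smooth axially symmetric function on $\overline{\Omega_0}$ which is even in $z$, depends only on $z$ in the jets, and depends only on $r$ in the sheet. Functions of $s$ are then defined on $\overline{\Omega_0}$. We use three of them.

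The first is $\rho(s)=r|_\Gamma$, which is increasing and comparable to $1+r$. The second is a smooth nondecreasing weight $\omega(s)$, equal to $e^{\mu s}$ for $s\le-1$ and to $1$ for $s\ge0$, where $\mu=\min\{\mu_0/3,1/2\}$. The third is the radius of analyticity
\[
\sigma(s)=\delta\Big(1+\int_s^\infty\omega\rho^{-2}ds\Big).
\]
The integral converges at both ends. We take $\delta>0$ so small that $\sigma\le d/2$ and that Lemma \ref{dir} below holds.

On $\Omega_0$ or $\Sigma_0$, let $\mathcal C^k$ be the H\"older space at scale $1/\rho$, with norm
\[
|f|_k=\sum_{j\le k}\sup\rho^{-j}|\nabla^jf|+\sup_{|x-x'|\le1/\rho(x)}\frac{|\nabla^kf(x)-\nabla^kf(x')|}{\rho(x)^{k+1/2}|x-x'|^{1/2}} .
\]
Write $f=\sum_{m\in\mathbb Z}f_m$, where $\p_\theta f_m=imf_m$. Let $\A^k$ be the space with norm
\[
\|f\|_k=\sum_m\big|e^{|m|\sigma}f_m\big|_k .
\]
Weighted spaces such as $\omega\rho^{-2}\A^k$ carry the obvious norms. We shall use the following facts.

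(a) $\A^k$ is a Banach algebra, up to an equivalent norm. Indeed, the functions $e^{-j\sigma}$, $j\ge0$, are bounded in $\mathcal C^k$ because $\sigma\ge\delta$.

(b) $f\in\A^{k+1}$ if and only if $f,\rho^{-1}\nabla f\in\A^k$. Indeed, $\p_{x_1}\pm i\p_{x_2}$ shift $m$ by one. Differentiation of the weight produces $|m|f_m\nabla\sigma=\mp i\,\p_\theta f_m\nabla\sigma$, and $\nabla\sigma\in\rho^{-2}\mathcal C^k$. In particular, $\p_\theta$ maps $\A^{k+1}$ into $\rho^2\A^k$.

(c) The trace on $\Sigma_0$ and the extension $\mathcal Ef=\chi(r)f(s,\theta)$ are bounded in $\A^k$. Here $\chi$ is smooth, vanishes for $r\le\frac14$, and equals one for $r\ge\frac12$.

The decrease of $\sigma$ makes integration in $s$ gain one derivative in $\theta$.

\begin{lemma}\label{transp}
Let $j,k\in\{0,1\}$. If $F\in\omega^{j+1}\rho^{-2}\A^k(\Sigma_0)$ and $f=\int_{-\infty}^sF\,ds$, then $f,f_\theta\in\omega^j\A^k(\Sigma_0)$, with norms bounded by a constant times that of $F$.
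\end{lemma}
\begin{proof}
Fix $m$. Put $\nu=\omega\rho^{-2}$, $\tilde f=e^{|m|\sigma}\omega^{-j}f_m$ and $\tilde F=e^{|m|\sigma}\omega^{-j}\nu^{-1}F_m$. Then
\begin{equation}\label{ode}
\tilde f_s+\big(\delta|m|\nu+j\omega_s/\omega\big)\tilde f=\nu\tilde F,\qquad 0\le\omega_s/\omega\le C\rho^{-2}.
\end{equation}
The function $M=1+|m|\rho^{-2}$ is nonincreasing in $s$, and it measures the azimuthal frequency at scale $1/\rho$. For functions $v$ of mode $m$ we have, uniformly in $m$,
\[
C^{-1}\sup M^{1/2}|v|\le|v|_0\le C\sup\big(M^{1/2}|v|+M^{-1/2}\rho^{-1}|v_s|\big),\qquad |v|_1\simeq|Mv|_0+|\rho^{-1}v_s|_0 .
\]
Since $\nu$ is integrable,
\[
\int_{-\infty}^s\nu(s')\exp\Big(-\delta|m|\int_{s'}^s\nu\Big)ds'\le\frac C{1+|m|}.
\]
Solving \eqref{ode} and using the monotonicity of $M$ and $\omega$, we get
\[
(1+|m|)M^{k+1/2}|\tilde f|\le C|\tilde F|_k,\qquad\text{and then}\qquad M^{k+1/2}|\tilde f_s|\le C\rho^{-2}|\tilde F|_k .
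\]
As $(1+|m|)\rho^{-2}\le M$, these bounds give $(1+|m|)|M^k\tilde f|_0\le C|\tilde F|_k$. For $k=1$, \eqref{ode} also gives
\[
(1+|m|)|\tilde f_s|_0\le C|M\tilde F|_0+C(1+|m|)|M\tilde f|_0\le C|\tilde F|_1 .
\]
Thus $(1+|m|)|\tilde f|_k\le C|\tilde F|_k$, and we sum over $m$.
\end{proof}

\begin{lemma}\label{dir}
If $\delta$ is small, then $\Delta$ is an isomorphism from $\{v\in\omega\rho^{-4}\A^2(\Omega_0):v=0\text{ on }\p\Omega_0\}$ onto $\omega\rho^{-2}\A^0(\Omega_0)$.
\end{lemma}
\begin{proof}
We first prove this with $\mathcal C^k$ in place of $\A^k$. By \eqref{MP} and exhaustion, a bounded right side gives a unique bounded solution. Consider the function $e^{-\mu|z|}(4-r^2)$ in the jets and the function $r^{-4}-z^2r^{-2}$ in the sheet. They are comparable to $\omega\rho^{-4}$, and their Laplacians are at most $-C^{-1}\omega\rho^{-2}$. Hence the solution is $O(\omega\rho^{-4})$. At scale $1/\rho$ the domain is uniformly smooth, and the Schauder estimates \cite[Chapter 6]{GT} give the assertion.

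Next,
\[
e^{|m|\sigma}\Delta e^{-|m|\sigma}-\Delta=-2|m|\nabla\sigma\cdot\nabla-|m|\Delta\sigma+m^2|\nabla\sigma|^2 .
\]
On mode $m$ we have $|m|=\mp i\p_\theta$. Also $\nabla\sigma$ has norm $O(\delta)$ in $\rho^{-2}\mathcal C^1$. So on mode $m$ this operator has norm $O(\delta)$ from $\omega\rho^{-4}\mathcal C^2$ to $\omega\rho^{-2}\mathcal C^0$, uniformly in $m$. We invert by a Neumann series and sum over $m$.
\end{proof}

Let $\Z$ be the Banach algebra of functions $F$ on $\Sigma_0$ with $F,F_s,F_\theta\in\A^0$. By (b), $\rho^{-2}\A^1\subset\Z\subset\A^1$. The space $\X$ consists of the pairs $(\psi,w)$, with $\psi$ even in $z$ and $w=\int_{-\infty}^sw_s\,ds$, such that
\[
\psi,\ \rho\nabla\psi,\ \rho^2\nabla^2\psi\in\omega\A^0(\Omega_0),\qquad \psi_s|_{\Sigma_0}\in\omega^2\rho^{-2}\Z,\qquad w_s\in\omega\rho^{-2}\A^1(\Sigma_0).
\]
Its norm is the sum of these norms. The target space is
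\[
\Y=\omega\rho^{-2}\A^0_{\rm even}(\Omega_0)\times\omega\rho^{-2}\A^1(\Sigma_0)\times\omega^2\rho^{-2}\Z .
\]
Both norms are equivalent to the sums of the norms of the modes. For $(\psi,w)\in\X$ we have, with bounds,
\begin{equation}\label{cons}
w,w_\theta\in\A^1,\qquad \psi_\theta|_{\Sigma_0}\in\omega\Z,\qquad \nabla\psi\in\omega\rho^{-1}\A^1,\qquad \psi_z\in\rho^{-3}\A^1\ \text{ in the sheet}.
\end{equation}
The first two assertions follow from Lemma \ref{transp}, and the third from (b). The last follows from $\psi_z=\int_0^z\psi_{zz}dz$, because $\sigma$ does not depend on $z$ in the sheet.

\subsection{Solvability of the linearized problem}

\begin{prop}\label{iso}
The operator $L$ in \eqref{L} is an isomorphism from $\X$ onto $\Y$.
\end{prop}
\begin{proof}
Write $L=L_0+\mathcal K$, where $\mathcal K(\psi,w)=(0,0,\kappa w/r)$. The operator $L_0$ is bounded by \eqref{cons}, since $\psi_n=c\psi_r+a\psi_z$ and $c=O_*(r^{-2})$ in the sheet.

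The system $L_0(\psi,w)=(F_1,F_2,F_3)$ is triangular. The third equation determines the trace $f=\int_{-\infty}^sF_3\,ds$ of $\psi$. By Lemma \ref{transp} and the definition of $\Z$,
\[
f,f_\theta,f_{\theta\theta}\in\omega\A^0,\qquad f_s,f_{ss},f_{s\theta}\in\omega\rho^{-2}\A^0 .
\]
Hence $\rho^j\nabla^j\mathcal Ef\in\omega\A^0$ for $j\le2$. Lemma \ref{dir} then determines $\psi-\mathcal Ef$, and the second equation determines $w$. So $L_0$ is an isomorphism.

By Proposition \ref{base}, $r\kappa\omega^{-2}\in\omega\rho^{-2}\A^k$ for all $k$. Hence on mode $m$, by \eqref{cons},
\[
\|\mathcal K(\psi,w)\|_\Y=\|r\kappa\omega^{-2}w\|_\Z\le C\|w\|_1\le\frac C{1+|m|}\|(\psi,w)\|_\X .
\]
Thus $L$ is invertible on all modes with $|m|$ large, with a uniform bound.

For fixed $m$, the function $r\kappa\omega^{-2}w$ and its derivatives in $s$ and $\theta$ are bounded in $\omega\rho^{-1}\mathcal C^1$. This space embeds compactly in $\mathcal C^0$, because $\omega\rho^{-1}\to0$ at both ends. So $L$ is a Fredholm operator of index zero on each mode. It is injective by Proposition \ref{nondeg}, and is therefore invertible on each of the finitely many remaining modes.
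\end{proof}

\subsection{The nonlinear problem in a fixed domain}
Let $\mathbf v=\chi_0re_r+(1-\chi_0)ze_z$, where $\chi_0(s)\in[0,1]$ is smooth, equals one in the jets and vanishes in the sheet. The function $N=r\,\mathbf v\cdot\mathbf n$ on $\Gamma$ equals $r^2c$ in the jet and $rha$ in the sheet. By Proposition \ref{base}, it lies between two positive constants, and $N_s\in\omega\rho^{-2}\A^k$ for all $k$. Let $\chi_1(z)$ be smooth and odd, equal to $0$ for $|z|\le1$ and to $1$ for $z\ge2$.

We look for $\Omega=\Phi(\Omega_0)$ and $\phi=\varphi\circ\Phi^{-1}$, where
\begin{equation}\label{ansatz}
\zeta=\mathcal E\Big(\eta+\frac wN\Big),\qquad \Phi(x)=\mathcal R_{\e\chi_1(z)}(x+\zeta\mathbf v),\qquad \varphi=\phi_0+\Big(\zeta+\frac{\zeta^2}2\Big)\mathbf v\cdot\nabla\phi_0+\psi .
\end{equation}
The term $\zeta^2/2$ cancels an error of order $1/r$ in the sheet. By \eqref{cons} and $\sigma\le d/2$,
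\begin{equation}\label{zeta}
\zeta,\ \rho\nabla\zeta\in\A^1(\Omega_0),\qquad \zeta_s|_{\Sigma_0}\in\omega\rho^{-2}\A^1 .
\end{equation}
For small real $(\psi,w,\e,\eta)$, the matrix $D\Phi$ is uniformly close to the identity. Any two points $x,x'$ of $\Omega_0$ are joined in $\Omega_0$ by a path of length at most $C|x-x'|$. Hence $\Phi$ is a bi-Lipschitz diffeomorphism of class $C^{2,1/2}$. It commutes with the reflection in $z=0$.

Let $A=\det D\Phi\,(D\Phi^TD\Phi)^{-1}$. Let $(g_{ij})$ be the metric induced by $\Phi$ on $\Sigma_0$, in the frame $(\p_1,\p_2)=(\p_s,r^{-1}\p_\theta)$. Then \eqref{fbp} is equivalent to
\[
\F(\psi,w;\e,\eta):=\Big(\Div(A\nabla\varphi),\ \ r\,\mathbf n\cdot A\nabla\varphi,\ \ \tfrac12\big(g^{ij}\p_i\varphi\,\p_j\varphi-1\big)\Big)=0 .
\]

\begin{lemma}\label{anal}
Near the origin, $\F$ is an analytic map with values in $\Y$. Moreover $\F(0)=0$ and $D_{(\psi,w)}\F(0)=L$.
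\end{lemma}
\begin{proof}
The expressions below are built from bounded affine functions of $(\psi,w,\eta)$ and entire functions of $\e$, by products and by inversion near the identity in the algebras $\A^k$ and $\Z$. So it suffices to check that each term has the required weight. By a partition of unity in $s$, this can be done in each region separately. In a bounded region it is clear, since there $\Z=\A^1$, $\varphi\in\A^2$ and $A,g_{ij}\in\A^1$.

{\bf Step 1. $\F_1$ and $\F_2$ in the upper jet.} The rotation is constant there and does not affect $A$ or $g_{ij}$. We have $A\in\A^1$ and $\varphi=-z+\text{const}+\tilde\psi$, with $\tilde\psi\in\omega\A^2$. The contribution of $\tilde\psi$ lies in $\omega\A^0\times\omega\A^1$. The function $-z$ is the pull-back of a linear function. It contributes $0$ to $\F_1$ and $-\tilde r\tilde r_s$ to $\F_2$, where $\tilde r=r(1+\zeta)$. By \eqref{zeta}, $\tilde r_s\in\omega\A^1$.

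{\bf Step 2. $\F_1$ and $\F_2$ in the sheet.} Here $\zeta$ is independent of $z$, and $\Phi$ multiplies $z$ by $1+\zeta$. The free surface is $z=H=h(1+\zeta)$, and both $\nabla H$ and $(rH)_r$ lie in $\rho^{-2}\A^1$. Let $\phi_*=r-z^2/(2r)$. Then $\varphi=\phi_*\circ\Phi+\tilde\psi$, where
\[
\tilde\psi=\psi+(\phi_0-\phi_*)+\Big(\zeta+\frac{\zeta^2}2\Big)z\,\p_z(\phi_0-\phi_*).
\]
Proposition \ref{base} gives $\nabla(\phi_0-\phi_*)=O_*(r^{-4})$. Hence
\[
\nabla\tilde\psi\in\rho^{-1}\A^1,\qquad \nabla^2\tilde\psi\in\rho^{-2}\A^0,\qquad \tilde\psi_z\in\rho^{-3}\A^1 .
\]
The contributions of $\phi_*\circ\Phi$ to $\F_1$ and $\F_2$ are
\[
-\frac{(1+\zeta)^3z^2}{2r^3}\in\rho^{-2}\A^0,\qquad -a\Big((rH)_r+\frac{H^2H_r}{2r}\Big)\in\rho^{-2}\A^1 .
\]
In horizontal and vertical blocks,
\[
A=\begin{pmatrix}(1+\zeta)\mathrm{Id}&-z\nabla\zeta\\-z\nabla\zeta^T&(1+z^2|\nabla\zeta|^2)/(1+\zeta)\end{pmatrix}.
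\]
Thus $\nabla A\in\rho^{-1}\A^0$, and the off-diagonal blocks lie in $\rho^{-2}\A^1$. Since $c=O_*(r^{-2})$, it follows that $\Div(A\nabla\tilde\psi)\in\rho^{-2}\A^0$ and $r\,\mathbf n\cdot A\nabla\tilde\psi\in\rho^{-2}\A^1$.

{\bf Step 3. $\F_3$.} In the jet,
\[
g_{11}=1+\tilde r_s^2-r_s^2,\qquad g_{12}=\tilde r_s\zeta_\theta,\qquad g_{22}=(1+\zeta)^2+\zeta_\theta^2 .
\]
In the sheet, $g_{ij}-\delta_{ij}=\p_iH\p_jH-\p_ih\p_jh\in\rho^{-4}\A^1\subset\rho^{-2}\Z$. Therefore
\[
g^{11}-1\in\omega^2\rho^{-2}\Z,\qquad g^{12}\in\omega\rho^{-2}\Z,\qquad g^{22}\in\Z .
\]
On $\Sigma_0$ write $\varphi=s+f$. The factor $\mathbf v\cdot\nabla\phi_0$ is $O(e^{-\mu_0z})$ in the jet, with all its derivatives. In the sheet it equals $-hc=O_*(r^{-3})$, and its derivative in $s$ is $c^2+h\kappa a=O_*(r^{-4})$. By \eqref{cons} and \eqref{zeta}, $f_s\in\omega^2\rho^{-2}\Z$ and $f_\theta\in\omega\Z$. Hence
\[
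2\F_3=g^{11}(1+f_s)^2-1+2\rho^{-1}g^{12}(1+f_s)f_\theta+\rho^{-2}g^{22}f_\theta^2\in\omega^2\rho^{-2}\Z .
\]

Finally, $\F(0)=0$ because the reference flow solves \eqref{fbp}. For $\e=0$ and $\eta=0$ we have, to first order, $\phi=\phi_0+\psi$, and the normal displacement is $\zeta\,\mathbf v\cdot\mathbf n=w/r$. So the derivative is \eqref{L}.
\end{proof}

\subsection{Existence of the oblique collision}
\

{\bf Proof of Theorem \ref{thm1}.} By Proposition \ref{iso} and Lemma \ref{anal}, the analytic implicit function theorem applies to $\F$ on the real subspaces of $\X$ and $\Y$. For small $(\e,\eta)$ it gives a zero of $\F$ with
\[
\|(\psi,w)\|_\X\le C\big(|\e|+\|\eta\|_{(d)}\big).
\]
Then \eqref{ansatz} defines a solution of \eqref{fbp} of class $C^{2,1/2}$, symmetric in $z$. The conditions at infinity are verified in Section 5.

The function $|\nabla\phi|^2$ is bounded, subharmonic and not constant, and it equals one on $\p\Omega$. The argument for \eqref{MP} applies to $\Omega$. So $|\nabla\phi|<1$, that is, $P>P_{at}$.

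By the strong maximum principle and Hopf's lemma, the reference flow has $U>0$ on the positive $z$-axis, $V>0$ on $\{z=0,\ r>0\}$, and $U_z(0)>0$. Thus the origin is the only critical point of $\phi_0$, and $\nabla^2\phi_0(0)=\frac12U_z(0)\operatorname{diag}(1,1,-2)$ is invertible. Moreover $|\nabla\phi_0|\to1$ at infinity. Since $\nabla\varphi-\nabla\phi_0$ is small uniformly, and small in $C^1$ near the origin, $\varphi$ has exactly one critical point. \qed

\section{Local uniqueness of the obliquely colliding jets}

{\bf Proof of Theorem \ref{thm2}.} For small $(\psi,w,\e,\eta)$, the flow \eqref{ansatz} solves \eqref{fbp} if and only if $(\psi,w)$ is a fixed point of $\mathrm{Id}-L^{-1}\F(\,\cdot\,;\e,\eta)$. By Lemma \ref{anal}, the derivative of this map has norm at most $\frac12$ on a fixed ball about $0$ in $\X$, provided $\e_0$ is small. So this ball contains only one fixed point. The fixed point is analytic in $(\e,\eta)$ because $\F$ is. \qed

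\section{Asymptotic behavior of the obliquely colliding jets}

{\bf Proof of Theorem \ref{thm3}.} In the upper jet, \eqref{ansatz} gives $R_*=R\,(1+\eta+w/N)$, and $w=O(\omega)$. Step 1 of Lemma \ref{anal} gives $\nabla\phi=\mathbf e+O(\omega)$. These are the first two estimates.

In the sheet $\zeta_s=O(r^{-2})$, so $\zeta=\zeta_+(\theta)+O(1/r)$. Since $\sigma\ge\delta$, the limit $\zeta_+$ is a bounded linear function of $(w,\eta)$ in the norm $\|\cdot\|_{(\delta)}$. Also $rh=\frac12+O(r^{-2})$. This gives the expansion of $H$, with $Q=\frac12(1+\zeta_+)$, and the analyticity of $Q$ in $\theta$ and in $(\e,\eta)$. Step 2 of Lemma \ref{anal} gives $\nabla\phi=\nabla\phi_*+O(1/r)=e_r+O(1/r)$.

Integrate $\Div\mathbf u=0$ and the horizontal components of $\Div(\mathbf u\otimes\mathbf u)+\nabla(P-P_{at})=0$ over the upper half of $\Omega$, truncated in the jet and in the sheet. The free surface and the plane $z=0$ contribute nothing. In the limit we obtain \eqref{mom}.

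Finally let $\eta=0$. The derivative $\p_\e\F(0)$ contains only the modes $m=\pm1$, and $L$ preserves modes. So $Q=\frac12+\e(Q_1\cos\theta+Q_2\sin\theta)+O(\e^2)$ for some constants $Q_1,Q_2$. By \eqref{mom}, $Q_1=1$ and $Q_2=0$. \qed

\section{Appendix}

\subsection{Proof of Proposition \ref{base}}
We use the following results on local minimizers $\Psi\le\frac12$ of
\[
\mathcal J(\Psi)=\int\Big(\frac{|\nabla\Psi|^2}r+r\chi_{\{\Psi<1/2\}}\Big)drdz
\]
in subdomains of $\{r>0\}$; see \cite{AC}, \cite{ACF2} and \cite[Chapter 3]{F1}.

(i) $\LL\Psi=0$ in the open set $\{\Psi<\frac12\}$. The free boundary is locally a smooth curve, on which $|\nabla\Psi|=r$.

(ii) Let the disc $B_{2\varrho}(X)$, $X=(r,z)$, lie in the domain. If $\Psi(X)<\frac12$, then $\sup_{B_\varrho(X)}(\frac12-\Psi)\ge C^{-1}r\varrho$. If $X$ is a free boundary point, then $|\nabla\Psi|\le Cr$ in $B_\varrho(X)$.

(iii) Locally uniform limits of translated or rescaled minimizers minimize the limiting functional locally. The free boundaries converge smoothly, and so do the functions on the fluid side.

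{\bf Step 1. Construction.} Let $\overline\Psi=\min\{r^2/2,\,rz,\,1/2\}$. Minimize $\mathcal J$ on the square $(0,l)^2$ with boundary values $\overline\Psi$. A minimizer exists and is nonnegative.

Take first $\Psi_*=r^2/2$ and then $\Psi_*=rz$, and put $v=(\Psi-\Psi_*)^+$. In both cases $\LL\Psi_*\le0$ and $|\nabla\Psi_*|\ge r$. Integration by parts gives
\[
0\ge\mathcal J(\Psi)-\mathcal J(\Psi-v)\ge\int_{\{\Psi<1/2\}}\frac{|\nabla v|^2}r .
\]
So $v_r\le0$ almost everywhere, and $v=0$. Thus $\Psi\le\overline\Psi$. The increasing rearrangement in $z$ now preserves the boundary values and does not increase $\mathcal J$. We may therefore assume $\Psi_z\ge0$.

Letting $l\to\infty$, we obtain a local minimizer in the quadrant. Put $G=\{\Psi<\frac12\}$. By (ii), $r\min\{r,z\}\le C$ in $G$. Away from the free boundary, the odd extension in $z$ of $\Psi/r^2$ is an axially symmetric harmonic function in $\R^5$, bounded by $\frac12\min\{1,r^{-2}\}$. Together with (ii), this shows that the velocity is smooth and bounded.

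{\bf Step 2. Geometry.} As $z\to\infty$, $\Psi$ increases to a minimizer which depends only on $r$. By (i), the limit is $\frac12\min\{r^2,1\}$. By (iii), the free boundary is a single graph $r=R(z)$ for large $z$, and the convergence is smooth.

The function $q^2$ is subharmonic in $\Omega_0$, and \eqref{MP} applies by Step 1. So $q<1$, and $\kappa=q_n>0$ by Hopf's lemma. Hence each component of $\{\Psi=\frac12\}$ is convex. Each extends to $z=\infty$, since $\Psi_z\ge0$, so there is only one. Its boundary $\Gamma$ has the asymptotes $r=1$ and $z=0$. The maximum principle gives $U,V>0$. This proves (1).

For large $r$ we have $\frac12\le rh\le C$, and by convexity $|h'|\le Cr^{-2}$. Magnify the flow by the factor $r_0$ about $(r_0,0)$ and let $r_0\to\infty$. Every limit is a bounded harmonic function in a horizontal strip, constant on both sides, with slope one on top. So it is linear. Hence $rh\to\frac12$, $q\to1$, and $U,V=O_*(1)$.

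{\bf Step 3. The jet.} Let $M(z_0)=\sup_{z\ge z_0}(1-U)$, which tends to zero. All derivatives of $U$ are bounded, so interpolation gives $|\nabla U|\le CM^{3/4}$ for $z\ge z_0$. From $(rV)_r=rU_z$ we get $V\le CM^{3/4}$. On $\Gamma$, therefore, $1-U\le V^2\le CM^{3/2}$. Compare the harmonic function $1-U$ with
\[
CM^{3/2}+\tfrac12Me^{-(z-z_0)/2}(4-r^2).
\]
This gives $M(z_0+6)\le\frac12M(z_0)$ for large $z_0$. Interpolation and $R'=-\tan\alpha$ yield (2).

{\bf Step 4. The sheet.} The function $\ell=-\log q\ge0$ is even in $z$, vanishes on $|z|=h$ and tends to zero. By \eqref{LLam},
\[
\LL\ell+\frac{2c}r\ell_n=-\frac{2a^2}{r^2}.
\]
The operator on the left maps $r^{-4}-z^2r^{-2}$ to $-2r^{-2}+O(r^{-4})$. So $\ell\le Cr^{-4}$ by comparison, and $\ell=O_*(r^{-4})$ by the Schauder estimates at scale $1/r$. Hence $\kappa=-\ell_n=O_*(r^{-3})$.

By \eqref{CR}, $\alpha_z=\ell_r-a^2/r$, and $\alpha=\pi/2$ on $z=0$. Integration gives first $\alpha=\pi/2+O_*(r^{-2})$, and then $\alpha=\pi/2-z/r+O_*(r^{-4})$. Together with $h'=-\cot\alpha$, this proves (3). \qed

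\subsection{An elementary inequality}

\begin{lemma}\label{elem}
If $0<\beta<\pi/2$ and $\beta/2\le x\le1$, then
\[
\sin\beta\cos\beta-2\beta\cos^2\beta+\frac{x^2\sin^2\beta}{2\beta}\le0.35\,\beta^2x .
\]
\end{lemma}
\begin{proof}
Let $\beta\ge1.15$. The sum of the first two terms is at most $\sin^2\beta/(8\beta)$, and $\frac14+x^2\le\frac54x$ for $\frac14\le x\le1$. So it suffices to have $\sin^2\beta/\beta^3\le0.56$. This quotient is decreasing, and it is less than $0.55$ at $\beta=1.15$.

Let $\beta\le1.15$. Then $\tan\beta<2\beta$, so the sum of the first two terms is negative, and it suffices to treat $x=1$. The inequality becomes $f_1\le f_2$, where
\[
f_1=\frac{\sin^2\beta}{2\beta^2}-0.35\beta,\qquad f_2=\cos^2\beta\,\Big(2-\frac{\tan\beta}\beta\Big).
\]
Both functions decrease on $(0,1.15]$, and
\[
f_1(0+)=0.5<f_2(0.65),\qquad f_1(0.65)<0.21<f_2(0.9),
\]
\[
f_1(0.9)<0.07<f_2(1.05),\qquad f_1(1.05)<0<f_2(1.15).
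\]
These four comparisons cover the interval.
\end{proof}

\end{document}
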